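\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pdim}{\operatorname{pdim}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\up}{{\uparrow}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}

\title[Antichain modules and hyperbolic groups]{Antichain modules and the rational cohomological dimension of hyperbolic groups}
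\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bestvina and Mess showed that a torsion-free group can have cohomological dimension two over $\QQ$ and three over $\ZZ$. A question in Kapovich's problem list on boundaries of groups asks whether the ratio of these two dimensions can be smaller than $2/3$ for a torsion-free hyperbolic group. We show that every rational number in $(0,1]$ occurs as such a ratio. To each antichain in a finite lattice we attach a torsion-free hyperbolic group whose cohomological dimension, over every field, is the projective dimension of the ideal generated by the antichain in the incidence algebra. Iterated substitution in Boolean lattices then gives groups of rational dimension $(5^m-1)/2$ and integral dimension $3(6^m-1)/5$.
\end{abstract}
\maketitle

\section{Introduction}
The \emph{cohomological dimension} $\cd_R\Gamma$ of a group $\Gamma$ over a commutative ring $R$ is the smallest length of a projective resolution
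$$0 \rightarrow P_n \rightarrow \cdots \rightarrow P_1 \rightarrow P_0 \rightarrow R \rightarrow 0$$
of the trivial $R\Gamma$-module. One always has $\cd_\QQ\Gamma\leq\cd_\ZZ\Gamma$. For a non-trivial finite group the two sides are $0$ and $\infty$, but for torsion-free groups it is hard to make them differ at all. They agree for fundamental groups of closed aspherical manifolds and for right-angled Artin groups. For a non-trivial torsion-free hyperbolic group, Bestvina and Mess \cite{BM} proved that $\cd_\ZZ\Gamma-1$ is the covering dimension of the Gromov boundary $\partial\Gamma$ and that $\cd_\QQ\Gamma-1$ is its rational cohomological dimension.

The same article contains an example with $\cd_\QQ\Gamma=2$ and $\cd_\ZZ\Gamma=3$. Examples of this kind among subgroups of Coxeter groups were studied by Bestvina \cite{Be} and by Dicks and Leary \cite{DL}, and Dranishnikov \cite{D1} realised the Pontryagin surfaces as boundaries of hyperbolic Coxeter groups. Direct powers have dimensions $2k$ and $3k$, so they increase the difference but leave the ratio unchanged. Dranishnikov \cite{D2} also constructed Markov compacta of rational dimension one and arbitrarily large covering dimension, but these are not known to be boundaries of groups. The following question is recorded in Kapovich's problem list \cite{K}:

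\begin{question}\label{mainquestion}
Is there a torsion-free hyperbolic group $\Gamma$ with $\cd_\QQ\Gamma/\cd_\ZZ\Gamma<2/3$?
\end{question}

We are not aware of an earlier example with ratio below $2/3$ among groups with a finite classifying space, hyperbolic or not. Our first main result shows that the ratio has no positive lower bound:

\begin{theorem}[Theorem \ref{thm:sequence}]\label{intro:sequence}
For every $m\geq1$ there is a torsion-free hyperbolic group $\Gamma_m$ with
$$\cd_\QQ\Gamma_m=\frac{5^m-1}{2}\qquad\text{and}\qquad\cd_\ZZ\Gamma_m=\cd_{\FF_2}\Gamma_m=\frac{3(6^m-1)}{5}.$$
\end{theorem}

The first pairs of dimensions are $(2,3)$, $(12,21)$ and $(62,129)$. Within a superlinear range, the dimensions over the prime fields can even be prescribed independently:

\begin{theorem}[Theorem \ref{thm:prescribed}]
For every finite set of primes $\Pi$ there is an $\varepsilon>0$ with the following property. Given integers $d\geq1$ and $d\leq e_p\leq d^{1+\varepsilon}$ for $p\in\Pi$, some torsion-free hyperbolic group has cohomological dimension $e_p$ over $\FF_p$ for $p\in\Pi$, and $d$ over all other prime fields.
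\end{theorem}

\begin{corollary}[Corollary \ref{cor:ratios}]
The ratios $\cd_\QQ\Gamma/\cd_\ZZ\Gamma$ of non-trivial torsion-free hyperbolic groups are exactly the rational numbers in $(0,1]$.
\end{corollary}

Our starting point is the work of Gottesman, Kl\'asz, Kleinau and Marczinzik \cite{GKKM}. They answered a question on noetherian rings by moving it to the incidence algebra $KL$ of a finite lattice $L$, where it turns into a question on the module $M_C=P(\hat0)/N_C$ attached to an antichain $C$. This module has a canonical projective resolution, the \emph{antichain resolution} of Iyama and Marczinzik \cite{IM}, and \cite{GKKM} determines when that resolution is minimal. We move Question \ref{mainquestion} to the same setting. The antichain resolution has the same shape over every field, and we turn it into the chain complex of a contractible space with a group action. The minimal resolution depends on the field, and it computes the cohomological dimension:

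\begin{theorem}[Theorem \ref{thm:realisation}]\label{intro:realisation}
For every non-empty antichain $C$ in a finite lattice $L$ there is a torsion-free hyperbolic group $\Gamma$ such that $\cd_K\Gamma=\pdim_{KL}N_C$ for every field $K$.
\end{theorem}

The closest earlier result is Bestvina's formula \cite{Be} for the virtual cohomological dimension of a Coxeter group. In the right-angled case, Constantinescu, Kahle and Varbaro \cite{CKV} identified this dimension with the regularity of the Stanley--Reisner ring of a flag complex. Petrosyan and Prytu{\l}a \cite{PP} extended Bestvina's method to other actions with a strict fundamental domain, and our upper bound on $\cd_K\Gamma$ is an algebraic form of that method. What matters in Theorem \ref{intro:realisation} is that there is no flag condition, since our antichains do not satisfy one. Asphericity comes instead from the systolic complexes of Januszkiewicz and \'Swi\k{a}tkowski \cite{JS1}; compare also their developments of billiards \cite{JS2}.

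The antichains behind Theorem \ref{intro:sequence} arise from Reisner's example \cite{R} of the projective plane by repeated substitution. The effect of substitution on multigraded Betti numbers was computed by Ayzenberg \cite{A}. Iterating a substitution to widen a gap is a standard device for Boolean functions, see for example \cite{NS}.

\section{Preliminaries}
Throughout, $K$ is a field and $L$ is a finite lattice with minimum $\hat0$. We view finite dimensional modules over the incidence algebra $KL$ as functors from $L$ to finite dimensional vector spaces. For $C\subseteq L$, let $\up C$ be the set of elements lying above some element of $C$. The simple module at $x$ is denoted by $S(x)$. Its projective cover $P(x)$ has value $K$ on $\up x$ and is zero elsewhere, with identity maps between the non-zero values. Its injective envelope is $I(x)$. The space $\Hom(P(x),P(y))$ is spanned by the inclusion if $y\leq x$, and is zero otherwise.

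Let $C$ be a non-empty antichain in $L$. As in \cite{IM,GKKM}, we write $N_C$ for the submodule of $P(\hat0)$ supported on $\up C$ and call $M_C=P(\hat0)/N_C$ the \emph{antichain module}. Fix a total order on $C$. Removing the term $P(\hat0)$ from the antichain resolution of $M_C$ \cite[Theorem 2.2]{IM} leaves a projective resolution $T_\bullet$ of $N_C$ with
\begin{equation}\label{eq:antichain}
T_r=\bigoplus_{S\subseteq C,\ |S|=r+1}P(\vee S).
\end{equation}
On the summand for $S=\{c_0,\ldots,c_r\}$, listed in the fixed order, the differential is the alternating sum of the inclusions $P(\vee S)\to P(\vee(S\setminus\{c_i\}))$. Exactness can be seen directly: the value of $T_\bullet$ at $y$ is the chain complex of the simplex on $\{c\in C\mid c\leq y\}$.

Let $Q_\bullet$ be the minimal projective resolution of $N_C$. It is a direct summand of $T_\bullet$ and is homotopy equivalent to it. We put
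$$d_K(C)=\pdim_{KL}N_C\qquad\text{and}\qquad\beta^K_{i,x}(C)=\dim_K\Ext^i_{KL}(N_C,S(x)).$$
Then $\beta^K_{i,x}(C)$ is the multiplicity of $P(x)$ in $Q_i$, and it vanishes for $x\notin\up C$. By minimality, the differential is non-zero on each summand $P(x)$ of $Q_i$ with $i\geq1$, and its non-zero components go to summands $P(y)$ with $y<x$.

We next recall what we need about groups. A simplicial complex is \emph{flag} if every set of pairwise adjacent vertices is a simplex. It is \emph{$7$-large} if it is flag and its $1$-skeleton has no induced cycle of length $4$, $5$ or $6$. It is \emph{$7$-systolic} if it is connected and simply connected and the links of all non-empty simplices are $7$-large.

\begin{theorem}[{\cite[Theorems 2.1 and 4.1]{JS1}}]\label{thm:JS}
A finite dimensional $7$-systolic complex is contractible, and its $1$-skeleton is Gromov hyperbolic.
\end{theorem}

\begin{corollary}\label{cor:large}
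A finite connected $7$-large complex is aspherical, and its fundamental group is torsion-free and hyperbolic.
\end{corollary}
\begin{proof}
Links in a flag complex are induced subcomplexes, and coverings preserve links. So the universal cover is $7$-systolic. The fundamental group acts freely and cocompactly on this contractible hyperbolic complex.
\end{proof}

Every torsion-free hyperbolic group has a finite classifying space. Its integral dimension can therefore be read off from fields by the following well-known fact.

\begin{lemma}\label{lem:fields}
If $\Gamma$ has a finite classifying space, then $\cd_\ZZ\Gamma$ is the maximum of $\cd_K\Gamma$ over all prime fields $K$.
\end{lemma}
\begin{proof}
Put $n=\cd_\ZZ\Gamma$. Tensoring a resolution with $K$ gives $\cd_K\Gamma\leq n$. The right $\ZZ\Gamma$-module $D=H^n(\Gamma;\ZZ\Gamma)$ is finitely generated and non-zero, and $H^n(\Gamma;K\Gamma)\cong D\otimes_\ZZ K$, see \cite[Section VIII.6]{Br}. Hence $D$ has a simple quotient. A simple module is a vector space over some prime field $K$, and $D\otimes_\ZZ K\neq0$ for this $K$.
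\end{proof}

\section{Finite groups without short cycles of cosets}
This section provides the finite groups used in our construction. Groups of this kind were constructed by Januszkiewicz and \'Swi\k{a}tkowski \cite{JS1} and by Otto \cite{O}. We give a full proof of the version that we need, following Otto's method of amalgamating Cayley graphs along a chain.

Let $V$ be a finite set and $W=\langle s_v,\ v\in V\mid s_v^2=1\rangle$. For $I\subseteq V$, let $W_I$ be the subgroup generated by the $s_v$ with $v\in I$. Let $\rho_I$ be the endomorphism of $W$ that fixes these generators and sends the others to $1$. Note that $\rho_I\rho_J=\rho_{I\cap J}$.

\begin{definition}
A quotient $G=W/R$ is \emph{admissible} if it is finite, $R\subseteq[W,W]$, and $\rho_I(R)\subseteq R$ for all $I\subseteq V$. We write $G_I$ for the image of $W_I$ and call $gG_I$ a \emph{coset of type $I$}. In this section, all cosets are of this form.
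\end{definition}

The maps $\rho_I$ descend to every admissible quotient. So does the character $\operatorname{sgn}\colon W\to\{\pm1\}$ that sends each generator to $-1$.

\begin{lemma}\label{lem:helly}
Let $G$ be admissible.
\begin{enumerate}
\item We have $G_I\cap G_J=G_{I\cap J}$. Thus cosets of types $I$ and $J$ are disjoint or meet in a coset of type $I\cap J$.
\item Pairwise intersecting cosets have a common element.
\end{enumerate}
\end{lemma}
\begin{proof}
If $g\in G_I\cap G_J$, then $g=\rho_I(g)\in\rho_I(G_J)=G_{I\cap J}$. This proves (1).

For (2), first take three cosets. After a translation they are $G_I$, $G_J$ and $aG_{J'}=bG_{J'}$ with $a\in G_I$ and $b\in G_J$. Applying $\rho_I$ to $a^{-1}b\in G_{J'}$ gives $a^{-1}\rho_I(b)\in G_{J'}$. So the element $\rho_I(b)\in G_{I\cap J}$ lies in all three. In a larger family, the intersection of two members is therefore a coset that meets all other members, and we conclude by induction.
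\end{proof}

A \emph{string} of length $\ell$ in $G$ is a sequence $U=(U_1,\ldots,U_\ell)$ of cosets, of types $I_1,\ldots,I_\ell$, such that any two consecutive terms meet and no three consecutive terms have a common element. Let $\Omega(U)$ be the set of pairs $(g,i)$ with $g\in U_i$, where $(g,i)$ is identified with $(g,i+1)$ for $g\in U_i\cap U_{i+1}$. Each point has either one representative or two with consecutive indices.

The group $W$ acts on $\Omega(U)$ from the right as follows. If a point has a representative $(g,i)$ with $v\in I_i$, then $s_v$ sends it to $(gs_v,i)$. Otherwise $s_v$ fixes it. This is well defined, because $U_i\cap U_{i+1}$ is stable under $s_v$ for $v\in I_i\cap I_{i+1}$, and $s_v^2$ acts trivially.

\begin{lemma}\label{lem:strings}
There is an admissible quotient $G=W/R$ such that $R$ acts trivially on $\Omega(U)$ for every string $U$ in $G$ of length at most $6$.
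\end{lemma}
\begin{proof}
All strings in this proof have length at most $6$. We define admissible quotients $G^j=W/R_j$, starting from $R_0=[W,W]$. Let $R_{j+1}$ consist of those $w\in R_j$ for which $\rho_I(w)$ acts trivially on $\Omega(U)$, for all $I\subseteq V$ and all strings $U$ in $G^j$ whose types have at most $j$ elements. This is a finite intersection of normal subgroups of finite index, and it is stable under all $\rho_I$. So $G^{j+1}$ is admissible. We prove by induction on $j$ that
\begin{equation}\label{eq:stable}
R_{j+1}\cap W_J=R_j\cap W_J\qquad\text{whenever }|J|\leq j.
\end{equation}
This is clear for $j=0$. Let $j\geq1$ and $|J|\leq j$. The group $R_j\cap W_J$ is stable under all $\rho_I$. It therefore suffices to show that each $w\in R_j\cap W_J$ fixes each point $(g,i)$ of $\Omega(U)$, where $U$ is a string in $G^j$.

Put $E=gG^j_J$. Let $[a,b]$ be the largest interval of indices containing $i$ such that $U_t\cap U_{t+1}\cap E\neq\emptyset$ for $a\leq t<b$. By Lemma \ref{lem:helly},
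$$U'=(U_a\cap E,\ldots,U_b\cap E)$$
is a string with types $I_t\cap J$. By the maximality of $[a,b]$, a point of $\Omega(U')$ has no further representatives in $\Omega(U)$. Hence $\Omega(U')$ is a $W_J$-subset of $\Omega(U)$ containing $(g,i)$. It is a single $W_J$-orbit, since consecutive terms of $U'$ meet.

Suppose first that $J\subseteq I_t$ for some $t\in[a,b]$. Then $E\times\{t\}$ is a $W_J$-orbit, so it is all of $\Omega(U')$. The action on it is right multiplication in $G^j$, and thus $w$ acts trivially.

Otherwise all types of $U'$ have at most $j-1$ elements. By the induction hypothesis, the projection $\pi\colon G^j\to G^{j-1}$ is injective on each term of $U'$. For consecutive terms we have $\pi(U'_t\cap U'_{t+1})=\pi(U'_t)\cap\pi(U'_{t+1})$, because one side is contained in the other and both are cosets of the same type. It follows that $\pi(U')$ is a string in $G^{j-1}$ and that $\Omega(U')\cong\Omega(\pi(U'))$ as $W$-sets. Now $w$ acts trivially by the definition of $R_j$. This proves \eqref{eq:stable}.

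For $j=|V|$ and $J=V$ we obtain $R_{j+1}=R_j$. So $G=G^{|V|}$ has the required property.
\end{proof}

\begin{proposition}\label{prop:nocycles}
Let $G$ be as in Lemma \ref{lem:strings} and let $4\leq\ell\leq6$. There are no cosets $U_i$, $i\in\ZZ/\ell$, such that cyclically consecutive ones meet and all other pairs are disjoint.
\end{proposition}
\begin{proof}
Such cosets would form a string $U=(U_1,\ldots,U_\ell)$. Choose $g_i\in U_i\cap U_{i+1}$ for $i\in\ZZ/\ell$, and $w_i\in W_{I_i}$ with $g_{i-1}w_i=g_i$. The product $w=w_1\cdots w_\ell$ lies in $R$, since $g_0=g_\ell$. But it sends the point $(g_0,1)$ of $\Omega(U)$ to the different point $(g_\ell,\ell)$, a contradiction.
\end{proof}

\section{Hyperbolic groups from antichain modules}
Let $C$ be a non-empty antichain in a finite lattice $L$. We take $V=\up C$ as the set of generators and choose $G$ as in Lemma \ref{lem:strings}. For $x\in V$ put $H_x=G_{\up x}$. Since $\up x\cap\up y=\up(x\vee y)$, Lemma \ref{lem:helly} gives
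\begin{equation}\label{eq:join}
H_x\cap H_y=H_{x\vee y}.
\end{equation}

\begin{definition}
The \emph{coset complex} $\Sigma$ of $C$ has as vertices the pairs $(c,gH_c)$ with $c\in C$ and $g\in G$. A set of vertices is a simplex if its cosets have a common element. The first coordinates of the vertices of a simplex are distinct, and they form a subset of $C$ which we call the \emph{label} of the simplex.
\end{definition}

The group $G$ acts on $\Sigma$ and preserves labels. For $\emptyset\neq S\subseteq C$, it acts transitively on the simplices with label $S$. By \eqref{eq:join}, the stabiliser of $\sigma_S=\{(c,H_c)\mid c\in S\}$ is $H_{\vee S}$.

\begin{lemma}\label{lem:Sigma}
The complex $\Sigma$ is connected and aspherical, and $\Gamma=\pi_1(\Sigma)$ is torsion-free and hyperbolic.
\end{lemma}
\begin{proof}
The subgroups $H_c$ generate $G$ because $V=\up C$, so $\Sigma$ is connected. It is flag by Lemma \ref{lem:helly} (2), and then $7$-large by Proposition \ref{prop:nocycles}. Now apply Corollary \ref{cor:large}.
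\end{proof}

No field was involved in the construction of $\Gamma$. We can now prove Theorem \ref{intro:realisation}:

\begin{theorem}\label{thm:realisation}
For every field $K$, the group $\Gamma=\pi_1(\Sigma)$ satisfies $\cd_K\Gamma=d_K(C)$. Moreover, $H_d(\Gamma;K)\neq0$ for $d=d_K(C)$.
\end{theorem}
\begin{proof}
Let $\Lambda$ be the set of joins of non-empty subsets of $C$, and let $\mathcal P$ be the category of finite direct sums of modules $P(x)$ with $x\in\Lambda$. The resolutions $T_\bullet$ and $Q_\bullet$ are homotopy equivalent complexes in $\mathcal P$, and $Q_\bullet$ has length $d=d_K(C)$.

We first show $\cd_K\Gamma\leq d$. Let $\widetilde\Sigma$ be the universal cover. Let $\widetilde G$ be the group of pairs consisting of an element of $G$ and a lift of its action to $\widetilde\Sigma$. There is an exact sequence
$$1\rightarrow\Gamma\rightarrow\widetilde G\rightarrow G\rightarrow1.$$
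Fix a lift of the simplex $\sigma_C$, and let $\widetilde\sigma_S$ be its face with label $S$. The group $\Gamma$ permutes the lifts of any simplex simply transitively. Hence $\widetilde G$ is transitive on the simplices of $\widetilde\Sigma$ with label $S$, and the stabiliser of $\widetilde\sigma_S$ maps isomorphically onto $H_{\vee S}$.

For $x\in\Lambda$ put $C_x=\{c\in C\mid c\leq x\}$, and let $\widetilde H_x$ be the stabiliser of $\widetilde\sigma_{C_x}$. As labels are preserved, the stabiliser of a simplex fixes all its faces. This has two consequences. First, $\widetilde H_x\subseteq\widetilde H_y$ for $y\leq x$. Second, if $\vee S=x$, then $\widetilde H_x$ is contained in the stabiliser of $\widetilde\sigma_S$. These two groups are then equal, because both map isomorphically onto $H_x$.

We therefore have a $K$-linear functor $\Phi$ from $\mathcal P$ to $K\Gamma$-modules with
$$\Phi(P(x))=K[\widetilde G/\widetilde H_x],$$
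which sends the inclusion $P(x)\to P(y)$ to the natural projection. Its values are free modules, since $\Gamma$ acts freely on the simplices of $\widetilde\Sigma$. The simplices with label $S$ form a basis of $\Phi(P(\vee S))$, and the projections are the face maps. Comparing with \eqref{eq:antichain}, we get
$$\Phi(T_\bullet)=C_\bullet(\widetilde\Sigma;K).$$
This is a resolution of $K$ by Lemma \ref{lem:Sigma}. Additive functors preserve homotopy equivalences, so $\Phi(Q_\bullet)$ is a free resolution of $K$ of length $d$.

It remains to show $H_d(\Gamma;K)\neq0$, which implies $\cd_K\Gamma\geq d$. The functor $\Psi$ on $\mathcal P$ with $\Psi(P(x))=K[G/H_x]$ sends $T_\bullet$ to $C_\bullet(\Sigma;K)$. With the convention $Q_{-1}=0$, we obtain
$$H_d(\Gamma;K)=H_d(\Sigma;K)\cong\ker\big(\Psi(Q_d)\rightarrow\Psi(Q_{d-1})\big).$$
Choose a summand $P(x)$ of $Q_d$, put $J=V\setminus\up x$, and consider
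$$\xi=\sum_{g\in G_J}\operatorname{sgn}(g)\,gH_x\ \in\ \Psi(P(x)).$$
Since $G_J\cap H_x=1$, the cosets in this sum are distinct, so $\xi\neq0$. If $y\in\Lambda$ and $y<x$, then $s_y$ lies in both $G_J$ and $H_y$. The terms for $g$ and $gs_y$ therefore cancel in $K[G/H_y]$. By minimality, the differential of $Q_\bullet$ maps $P(x)$ only to summands $P(y)$ with $y<x$. Thus $\xi$ lies in the kernel.
\end{proof}

\begin{example}\label{ex:boolean}
Let $C$ be the set of atoms of the Boolean lattice of rank $d+1$. This is a Boolean antichain in the sense of \cite{GKKM}. Its subsets have distinct joins, so $T_\bullet$ is minimal. Hence $\cd_K\Gamma=d$ for every field $K$.
\end{example}

\section{On substitution of antichains in Boolean lattices}
We now look for antichains whose resolution shortens much more in characteristic zero than in characteristic $p$. Let $B(V)$ be the lattice of subsets of a finite set $V$. For a simplicial complex $\Delta$ on $V$, let $C(\Delta)\subseteq B(V)$ be the antichain of complements of facets. Thus $X\in\up C(\Delta)$ if and only if $V\setminus X\in\Delta$. The next lemma is a form of Hochster's formula, see \cite[Chapter 1]{MS}.

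\begin{lemma}\label{lem:hochster}
If $V\setminus X\in\Delta$, then $\beta^K_{i,X}(C(\Delta))=\dim_K\widetilde H^{i-1}(\lk_\Delta(V\setminus X);K)$.
\end{lemma}
\begin{proof}
Dualising the antichain resolution for the lower covers of $X$ gives an injective coresolution of $S(X)$. Its $i$-th term is the sum of the modules $I(X\setminus Y)$ over the $i$-element subsets $Y$ of $X$. The space $\Hom(N_{C(\Delta)},I(X\setminus Y))$ is $K$ if $(V\setminus X)\cup Y\in\Delta$, and zero otherwise. So applying $\Hom(N_{C(\Delta)},-)$ yields the augmented cochain complex of the link, shifted by one.
\end{proof}

\begin{example}\label{ex:RP2}
Let $\Delta$ be the triangulation of the real projective plane with facets
$$123,\ 124,\ 135,\ 146,\ 156,\ 236,\ 245,\ 256,\ 345,\ 346.$$
Its triangles, edges and vertices give non-zero numbers $\beta^K_{i,X}$ with $(i,|X|)=(0,3)$, $(1,4)$ and $(2,5)$ over every field. The empty face contributes only in characteristic $2$, where it gives $(2,6)$ and $(3,6)$. So in characteristic $2$ the minimal resolution is one step longer, and it also involves a larger subset $X$. It is the second difference that substitution amplifies.
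\end{example}

Call an antichain in a Boolean lattice \emph{proper} if it is non-empty and different from $\{\emptyset\}$.

\begin{definition}
Let $C\subseteq B(V)$ and $D\subseteq B(V')$ be proper antichains. Write the elements of $B(V\times V')=B(V')^V$ as families $Z=(Z_v)_{v\in V}$, and consider the order-preserving map
$$\varphi\colon B(V\times V')\rightarrow B(V),\qquad\varphi(Z)=\{v\in V\mid Z_v\in\up D\}.$$
The \emph{substitution} $C\circ D$ is the set of minimal elements of $\varphi^{-1}(\up C)$. It is again a proper antichain.
\end{definition}

The following is the counterpart for projective dimension of Ayzenberg's computation \cite{A}.

\begin{proposition}\label{prop:substitution}
For proper antichains $C$ and $D$ and every field $K$,
$$d_K(C\circ D)=\max\{\,i+|X|\cdot d_K(D)\mid\beta^K_{i,X}(C)\neq0\,\}.$$
\end{proposition}
\begin{proof}
Put $e=d_K(D)$, and let $Q_\bullet$ be the minimal resolution of $N_C$. Pullback along $\varphi$ is exact, and $\varphi^*N_C=N_{C\circ D}$. For each $Z$ we thus have a spectral sequence
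$$E_1^{i,j}=\Ext^j(\varphi^*Q_i,S(Z))\ \Longrightarrow\ \Ext^{i+j}(N_{C\circ D},S(Z)).$$
The module $\varphi^*P(X')$ is the external tensor product of one copy of $N_D$ for each $v\in X'$ and one copy of $P(\emptyset)$ for each $v\notin X'$. The K\"unneth formula gives
\begin{equation}\label{eq:kunneth}
\Ext^*(\varphi^*P(X'),S(Z))\cong\bigotimes_{v\in X'}\Ext^*(N_D,S(Z_v))\otimes\bigotimes_{v\notin X'}\Hom(P(\emptyset),S(Z_v)).
\end{equation}
This vanishes in degrees above $|X'|e$. Hence $d_K(C\circ D)$ is at most the stated maximum.

Conversely, let $(i,X)$ attain the maximum. Then $P(X)$ does not occur in $Q_{i'}$ for $i'>i$. Choose $Y\subseteq V'$ with $\beta^K_{e,Y}(D)\neq0$ and take $Z=X\times Y$. As $D$ is proper, we have $Y\neq\emptyset$ and $\Ext^*(N_D,S(\emptyset))=0$. So \eqref{eq:kunneth} vanishes for $X'\neq X$, while for $X'=X$ it is non-zero in degree $|X|e$. Consequently $E_1^{i,|X|e}\neq0$, and $E_1^{i',j}=0$ whenever $i'>i$ or $j>|X|e$.

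The differential on the first page is induced by the components $P(X)\to P(X)$ of the differential of $Q_\bullet$, and these vanish by minimality. On later pages, the differentials into and out of position $(i,|X|e)$ vanish for degree reasons. Therefore $\Ext^{i+|X|e}(N_{C\circ D},S(Z))\neq0$.
\end{proof}

For a prime $p$, fix a triangulation $\Delta_p$ of the space obtained by attaching a disc to a circle along a $p$-fold covering of its boundary. Let $n=n(p)\geq4$ be the number of vertices. For $p=2$ we use Example \ref{ex:RP2}, so that $n(2)=6$. Define
$$C_1=C(\Delta_p),\qquad C_{m+1}=C_1\circ C_m,$$
and
\begin{equation}\label{eq:ab}
a_m=2\,\frac{(n-1)^m-1}{n-2},\qquad b_m=3\,\frac{n^m-1}{n-1}.
\end{equation}

\begin{corollary}\label{cor:iteration}
We have $d_K(C_m)=a_m$ if $\chr K\neq p$, and $d_K(C_m)=b_m$ if $\chr K=p$.
\end{corollary}
\begin{proof}
We apply Lemma \ref{lem:hochster} to $\Delta_p$. Links of non-empty faces have dimension at most one, so they contribute only pairs with $i\leq2$ and $|X|\leq n-1$. The pair $(2,n-1)$ occurs over every field: each edge of $\Delta_p$ lies in at least two triangles, so each vertex link is a graph containing a cycle. The empty face contributes nothing if $\chr K\neq p$, since $\Delta_p$ is then $K$-acyclic. It contributes $(2,n)$ and $(3,n)$ if $\chr K=p$. Hence $d_K(C_1)$ is $2$ or $3$, respectively, and Proposition \ref{prop:substitution} gives
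$$d_K(C_{m+1})=\begin{cases}2+(n-1)\,d_K(C_m)&\text{if }\chr K\neq p,\\ 3+n\,d_K(C_m)&\text{if }\chr K=p.\end{cases}$$
The sequences \eqref{eq:ab} solve these recursions.
\end{proof}

\section{The ratio of rational and integral dimension}
We now combine the last two sections.

\begin{theorem}\label{thm:sequence}
For every prime $p$ and every $m\geq1$ there is a torsion-free hyperbolic group $\Gamma_m$ such that $\cd_K\Gamma_m=a_m$ for all fields of characteristic different from $p$, and $\cd_\ZZ\Gamma_m=\cd_{\FF_p}\Gamma_m=b_m$. For $p=2$ these numbers are $a_m=(5^m-1)/2$ and $b_m=3(6^m-1)/5$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{thm:realisation} to $C_m$, and use Corollary \ref{cor:iteration} and Lemma \ref{lem:fields}.
\end{proof}

\begin{example}
Let $p=2$. The antichain $C_2$ lies in the Boolean lattice of rank $36$, and
$$\frac{\cd_\QQ\Gamma_2}{\cd_\ZZ\Gamma_2}=\frac{12}{21}<\frac23.$$
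So the answer to Question \ref{mainquestion} is yes. By \cite{BM}, the boundary $\partial\Gamma_2$ has covering dimension $20$ and rational cohomological dimension $11$. For general $m$ we have $a_m<5^m/2$ and $b_m\geq6^m/2$, whence $\cd_\ZZ\Gamma_m>(\cd_\QQ\Gamma_m)^{\log6/\log5}$.
\end{example}

To obtain the intermediate values, we restrict to a lower interval of the lattice.

\begin{lemma}\label{lem:restriction}
Let $C$ be a non-empty antichain in $L$ and $0\leq e\leq d_{\FF_p}(C)$. Then some finite lattice contains a non-empty antichain $C'$ with $d_{\FF_p}(C')=e$ and $d_K(C')\leq d_K(C)$ for all fields $K$.
\end{lemma}
\begin{proof}
Choose $x\in L$ minimal such that $\beta^{\FF_p}_{i,x}(C)\neq0$ for some $i\geq e$. Every such $i$ equals $e$. Indeed, if $i>e$, then the summand $P(x)$ of $Q_i$ maps non-trivially to a summand $P(y)$ of $Q_{i-1}$ with $y<x$, against the choice of $x$.

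Let $C'=\{c\in C\mid c\leq x\}$, regarded as an antichain in $[\hat0,x]$. Restriction to this interval is exact. It sends $P(y)$ to $P(y)$ if $y\leq x$, and to zero otherwise. Over any field it therefore sends the minimal resolution of $N_C$ to that of $N_{C'}$. Both assertions follow.
\end{proof}

\begin{theorem}\label{thm:prescribed}
Let $\Pi$ be a finite set of primes. There is an $\varepsilon>0$ such that, for all integers $d\geq1$ and $d\leq e_p\leq d^{1+\varepsilon}$ $(p\in\Pi)$, some torsion-free hyperbolic group $\Gamma$ satisfies $\cd_{\FF_p}\Gamma=e_p$ for $p\in\Pi$ and $\cd_K\Gamma=d$ for every other prime field $K$.
\end{theorem}
\begin{proof}
Fix $p\in\Pi$, and put $n=n(p)$ and $\theta=\log n/\log(n-1)>1$. For $d\geq2$ let $m$ be maximal with $a_m\leq d$. Then $d<a_{m+1}\leq(n-1)^{m+1}$, and hence
$$b_m\geq n^{m-1}>d^{\theta}/n^2.$$
So there is a $d_0\geq2$ such that $b_m\geq d^{(1+\theta)/2}$ for $d\geq d_0$. Choose $0<\varepsilon\leq(\theta-1)/2$ so small that $d^{1+\varepsilon}<d+1$ for $d<d_0$. As $\Pi$ is finite, one $\varepsilon$ serves for all $p\in\Pi$.

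Now let $d$ and the $e_p$ be given. If $e_p>d$, our choice of $\varepsilon$ forces $d\geq d_0$ and thus $e_p\leq b_m$. Lemma \ref{lem:restriction}, applied to $C_m$, and Theorem \ref{thm:realisation} then give a torsion-free hyperbolic group of dimension $e_p$ over $\FF_p$ and of dimension at most $d$ over all other prime fields. Let $\Gamma$ be the free product of these groups and the group from Example \ref{ex:boolean}. It is torsion-free and hyperbolic. Since $d\geq1$, its cohomological dimension over any field is the maximum of those of the factors.
\end{proof}

\begin{corollary}\label{cor:ratios}
A number is of the form $\cd_\QQ\Gamma/\cd_\ZZ\Gamma$ for a non-trivial torsion-free hyperbolic group $\Gamma$ if and only if it is rational and lies in $(0,1]$.
\end{corollary}
\begin{proof}
Such a group contains $\ZZ$, so $1\leq\cd_\QQ\Gamma\leq\cd_\ZZ\Gamma<\infty$. Conversely, let $1\leq a\leq b$ be integers and take $\Pi=\{2\}$. For large $k$ we have $kb\leq(ka)^{1+\varepsilon}$. Theorem \ref{thm:prescribed} and Lemma \ref{lem:fields} give a group with $\cd_\QQ\Gamma=ka$ and $\cd_\ZZ\Gamma=kb$.
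\end{proof}

Our results rule out any linear bound for $\cd_\ZZ$ in terms of $\cd_\QQ$. They do not decide whether there is a bound of some other kind, since the rational dimensions in Theorem \ref{thm:sequence} also tend to infinity. By Theorem \ref{thm:realisation}, a positive solution of the following problem on finite lattices would show that there is none.

\begin{problem}
Decide whether there are antichains $C$ for which $d_\QQ(C)$ is bounded while $d_{\FF_p}(C)$ is arbitrarily large.
\end{problem}

\begin{thebibliography}{GKKM}

\bibitem[A]{A} Ayzenberg, A.: {\it Substitutions of polytopes and of simplicial complexes, and multigraded Betti numbers.} Trans. Moscow Math. Soc. 2013, 175--202.

\bibitem[Be]{Be} Bestvina, M.: {\it The virtual cohomological dimension of Coxeter groups.} In: Geometric group theory, Vol. 1, London Math. Soc. Lecture Note Ser. 181, 19--23 (1993).

\bibitem[BM]{BM} Bestvina, M.; Mess, G.: {\it The boundary of negatively curved groups.} J. Amer. Math. Soc. 4, 469--481 (1991).

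\bibitem[Br]{Br} Brown, K. S.: {\it Cohomology of groups.} Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem[CKV]{CKV} Constantinescu, A.; Kahle, T.; Varbaro, M.: {\it Linear syzygies, hyperbolic Coxeter groups and regularity.} Compos. Math. 155, 1076--1097 (2019).

\bibitem[DL]{DL} Dicks, W.; Leary, I. J.: {\it On subgroups of Coxeter groups.} In: Geometry and cohomology in group theory, London Math. Soc. Lecture Note Ser. 252, 124--160 (1998).

\bibitem[D1]{D1} Dranishnikov, A. N.: {\it Boundaries of Coxeter groups and simplicial complexes with given links.} J. Pure Appl. Algebra 137, 139--151 (1999).

\bibitem[D2]{D2} Dranishnikov, A. N.: {\it Cohomological dimension of Markov compacta.} Topology Appl. 154, 1341--1358 (2007).

\bibitem[GKKM]{GKKM} Gottesman, T.; Kl\'asz, V.; Kleinau, M.; Marczinzik, R.: {\it Pure minimal injective resolutions and perfect modules for lattices.} arXiv preprint, November 2025.

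\bibitem[IM]{IM} Iyama, O.; Marczinzik, R.: {\it Distributive lattices and Auslander regular algebras.} Adv. Math. 398 (2022).

\bibitem[JS1]{JS1} Januszkiewicz, T.; \'Swi\k{a}tkowski, J.: {\it Simplicial nonpositive curvature.} Publ. Math. Inst. Hautes \'Etudes Sci. 104, 1--85 (2006).

\bibitem[JS2]{JS2} Januszkiewicz, T.; \'Swi\k{a}tkowski, J.: {\it Non-positively curved developments of billiards.} J. Topol. 3, 63--80 (2010).

\bibitem[K]{K} Kapovich, M.: {\it Problems on boundaries of groups and Kleinian groups.} Problem list, 2007.

\bibitem[MS]{MS} Miller, E.; Sturmfels, B.: {\it Combinatorial commutative algebra.} Graduate Texts in Mathematics 227, Springer, 2005.

\bibitem[NS]{NS} Nisan, N.; Szegedy, M.: {\it On the degree of Boolean functions as real polynomials.} Comput. Complexity 4, 301--313 (1994).

\bibitem[O]{O} Otto, M.: {\it Highly acyclic groups, hypergraph covers, and the guarded fragment.} J. ACM 59, No. 1 (2012).

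\bibitem[PP]{PP} Petrosyan, N.; Prytu{\l}a, T.: {\it Bestvina complex for group actions with a strict fundamental domain.} Groups Geom. Dyn. 14 (2020).

\bibitem[R]{R} Reisner, G. A.: {\it Cohen--Macaulay quotients of polynomial rings.} Adv. Math. 21,  30--49 (1976).

\end{thebibliography}
\end{document}
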